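\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue!55!black,citecolor=blue!55!black,
            urlcolor=blue!55!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\newtheorem{mainaddendum}[mainresult]{Addendum}
\newtheorem{mainremark}[mainresult]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Wu}{W^{u}}
\newcommand{\Ws}{W^{s}}
\newcommand{\ds}{d^{s}}
\newcommand{\du}{d^{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal H}
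\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\hY}{\widehat Y}

\title{Every Anosov flow is determined by its\\ strong unstable foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burniol Clotet~\cite{Burniol} showed that the strong unstable foliation of a
transitive $3$-dimensional Anosov flow determines the flow up to conjugacy and
a constant rescaling of time. Gogolev~\cite{Gogolev} extended this to some
classes of transitive flows in higher dimensions. We prove it for all Anosov
flows, transitive or not, in every dimension. We also treat compact group
extensions without any non-integrability assumption.
\end{abstract}

\section{Results}
\label{sec:results}

Consider two $C^1$ Anosov flows $X^t\colon M\to M$ and $Y^t\colon N\to N$ on
closed connected manifolds. In the terminology of~\cite{Gogolev}, an
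\emph{unstable equivalence} is a homeomorphism $\varphi\colon N\to M$ which
takes each leaf of the strong unstable foliation $\Wu_Y$ onto a leaf of
$\Wu_X$. Strong unstable leaves are the classes of backward asymptotic points,
so any conjugacy between $Y^t$ and $X^{\lambda t}$, $\lambda>0$, is an
unstable equivalence. This paper is about the converse problem of producing a
conjugacy from an equivalence.

The problem is a topological counterpart of Ratner's rigidity theorem for
horocycle flows~\cite{Ratner}. It was raised by Marcus~\cite{Marcus}, who
solved it for geodesic flows of negatively curved surfaces; another proof was
found by Abe~\cite{Abe}. Burniol Clotet~\cite{Burniol} solved it for
transitive flows on $3$-manifolds. The closest work to ours is that of
Gogolev~\cite{Gogolev}, who considered transitive flows in any dimension. He
obtained the conjugacy when $\dim E^s=1$, and also when $X^t$ is locally
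$su$-non-degenerate, meaning that no non-trivial local stable holonomy takes
an unstable plaque into an unstable plaque. For flows with $E^u_X$ of class
$C^1$ his main theorem is a dichotomy: the conjugacy exists, or else some
non-zero invariant subbundle of $E^s_X$ integrates jointly with $E^u_X$. We
show that the conjugacy always exists.

\begin{mainresult}
\label{thm:main}
Suppose that two Anosov flows $X^t\colon M\to M$ and $Y^t\colon N\to N$ admit
an unstable equivalence $\varphi$. Then for some $\lambda>0$ and some
homeomorphism $\psi\colon N\to M$ we have
\[
  \psi\circ Y^t=X^{\lambda t}\circ\psi,\qquad t\in\R.
\]
\end{mainresult}

There is no hypothesis on the dimension, on the regularity of the invariant
bundles, or on their joint integrability. Transitivity is not assumed either,
so the theorem is new already in dimension three, where it covers flows such
as those of Franks and Williams~\cite{FW}. The constant $\lambda$ is the ratio
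of the topological entropies.

The proof uses very little about the second flow.

\begin{mainaddendum}
\label{add:expanding}
In Theorem~\ref{thm:main} the flow $Y^t$ need not be Anosov: it may be any
$C^1$ flow with a uniformly expanding foliation $\Wu_Y$. Moreover, $\psi$ can
be chosen isotopic to $\varphi$ through unstable equivalences.
\end{mainaddendum}

See Definition~\ref{def:expanding} for expanding foliations. The addendum
applies, for instance, when $\Wu_Y$ is the strong unstable foliation of a
partially hyperbolic flow.

For mixing flows we can describe all unstable equivalences. The description
is in the spirit of the theorems of Benardete~\cite{Benardete} and
Witte~\cite{Witte} on foliations of homogeneous spaces.

\begin{mainresult}
\label{thm:structure}
Let $X^t\colon M\to M$ be a topologically mixing Anosov flow. There is a free
continuous action on $M$ of a connected, simply connected, nilpotent Lie group
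$\cN$, possibly trivial, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The group $\cN$ is normalized by $X^t$, preserves each strong stable
leaf, and permutes the strong unstable leaves.
\item Every unstable equivalence $\varphi$ between an Anosov flow $Y^t$ and
$X^t$ factors as $\varphi=g\circ u\circ\psi$, where $\psi$ conjugates $Y^t$ to
$X^{\lambda t}$ for some $\lambda>0$, the homeomorphism $u$ preserves each
leaf of $\Wu_X$, and $g\in\cN$.
\end{enumerate}
\end{mainresult}

The same method applies to compact group extensions. The next theorem was
proved in~\cite[Theorem~5]{Gogolev} assuming that $\Wu_X$ is minimal, that
$X^t$ is locally $su$-non-degenerate, and that $Y^t$ is partially hyperbolic
and dynamically coherent.

\begin{mainresult}
\label{thm:extension}
Let $X^t\colon M\to M$ be an isometric extension of an Anosov flow by a
compact Lie group $K$, and suppose that $\Wu_X$ has a dense leaf. Let
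$Y^t\colon N\to N$ be a flow with a uniformly expanding foliation $\Wu_Y$. If
an unstable equivalence exists, then for some $\lambda>0$, some one-parameter
subgroup $k(t)$ of $K$ and some homeomorphism $\psi\colon N\to M$ we have
\[
  \psi(Y^tx)=X^{\lambda t}(\psi(x))\cdot k(t),\qquad x\in N,\ t\in\R.
\]
\end{mainresult}

Here some assumption on $\Wu_X$ is necessary. Take a volume-preserving Anosov
flow, let $X^t$ be its product with the identity of the circle, and let $Y^t$
be its product with a slow circle flow having one sink and one source. The
strong unstable foliations coincide. However, $Y^t$ has wandering points,
while all the flows $y\mapsto X^{\lambda t}(y)\cdot k(t)$ preserve volume.

For mixing flows, the proofs in~\cite{Marcus,Abe,Burniol,Gogolev} reach the
conjugacy by showing that $\varphi$ respects the weak unstable foliations.
This is false in general, as one sees from an algebraic flow of
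Tomter~\cite{Tomter}. The same flow gives a negative answer to the question
in~\cite[Section~1]{Gogolev} of whether the second case of the dichotomy
forces $E^s\oplus E^u$ to be integrable.

\begin{mainremark}
\label{rem:example}
There is a mixing Anosov flow on a $7$-manifold, with analytic invariant
bundles, for which $E^s\oplus E^u$ is not integrable, but $E$ and $E\oplus E^u$
are integrable for an invariant subbundle $E\subset E^s$ of rank two. This
flow has unstable self-equivalences, arbitrarily close to the identity, which
do not preserve the weak unstable foliation.
\end{mainremark}

\section{Preliminaries}
\label{sec:preliminaries}

Manifolds are closed and connected, and flows are $C^1$ unless they are only
said to be continuous. We refer to~\cite{FH} for invariant manifolds, local
product structure and the closing lemma.

\begin{definition}
A non-singular flow $X^t$ is \emph{Anosov} if the tangent bundle has a
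continuous invariant splitting $E^s\oplus\R X\oplus E^u$, where $E^s$ and $E^u$
are non-zero and are contracted at a uniform exponential rate in positive and
in negative time, respectively.
\end{definition}

\begin{theorem}[Anosov alternative~{\cite[Theorem~1.8]{Plante}}]
\label{thm:alternative}
A transitive Anosov flow which is not a suspension with constant roof function
is topologically mixing, and each of its strong unstable leaves is dense.
\end{theorem}

\begin{definition}
Let $K$ be a compact Lie group and let $M\to B$ be a principal $K$-bundle. A
flow $X^t$ on $M$ is an \emph{isometric extension} if it commutes with the
right $K$-action and projects to an Anosov flow on $B$. We give $M$ a
$K$-invariant Riemannian metric.
\end{definition}

\begin{definition}
\label{def:expanding}
A \emph{uniformly expanding foliation} of a flow $Y^t$ is an invariant
continuous foliation $\Wu_Y$, with $C^1$ leaves tangent to a non-zero
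continuous subbundle $E^u_Y$, such that
$\|DY^{-t}|_{E^u_Y}\|\le Ce^{-\chi t}$ for some $C,\chi>0$ and all $t\ge0$.
We call its leaves unstable leaves, and define unstable equivalences as
before.
\end{definition}

To prove all the results at once, from now on $X^t$ denotes an isometric
extension; Anosov flows are the case of trivial $K$. Its strong stable and
strong unstable foliations are $\Ws$ and $\Wu$, and we usually omit the word
``strong''. The intrinsic distances in $\Ws$, $\Wu$ and $\Wu_Y$ are $\ds$,
$\du$ and $\du_Y$. They are complete on each leaf and are infinite between
different leaves. A set is \emph{saturated} if it is a union of unstable
leaves. We denote by $\cH$ the group of homeomorphisms of $M$ which map
unstable leaves onto unstable leaves.

The group $A=\R\times K$ acts on $M$ by
\[
  ay=X^t(y)\cdot k^{-1},\qquad a=(t,k),
\]
and this action preserves both foliations. We identify $X^t$ with the central
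element $(t,e)$. Put $\tau(a)=t$ and $|a|=|t|+d_K(k,e)$, where $d_K$ is a
bi-invariant distance on $K$. Then $|ab^{-1}|$ is a bi-invariant distance
on~$A$. We fix $C\ge1$ and $\chi,\kappa>0$ such that
\begin{gather}
 \ds(ay,az)\le Ce^{-\chi\tau(a)}\ds(y,z)\quad\text{if }\tau(a)\ge0,
 \label{eq:s}\\
 \du(ay,az)\le Ce^{\chi\tau(a)}\du(y,z)\quad\text{if }\tau(a)\le0,
 \label{eq:u}\\
 d^*(ay,az)\le Ce^{\kappa|a|}d^*(y,z)\quad\text{for all }a\in A,\ *\in\{s,u\},
 \label{eq:lip}
\end{gather}
and such that $C$ and $\chi$ also serve in Definition~\ref{def:expanding}.

We use the local product structure in the following form. There are
$\eps_0,\delta_0>0$ such that for any $y,z\in M$ at most one pair
$(a,w)\in A\times M$ satisfies
\begin{equation}\label{eq:product}
  |a|\le\eps_0,\qquad \ds(ay,w)\le\eps_0,\qquad \du(w,z)\le\eps_0 .
\end{equation}
We call this pair the \emph{product coordinates} of $(y,z)$. If
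$d(y,z)<\delta_0$, then it exists and depends continuously on $(y,z)$, and the
three quantities in~\eqref{eq:product} tend to zero uniformly with $d(y,z)$.
For an extension this follows from the same statement in the base, because
stable and unstable plaques project homeomorphically and $K$ acts simply
transitively on each fiber.

\begin{lemma}
\label{lem:leafwise}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\ds(y_n,z_n)$ is bounded and $d(y_n,z_n)\to0$, then
$\ds(y_n,z_n)\to0$.
\item Consider a uniformly equicontinuous family of maps $h$ between saturated
subsets of $M$ or $N$ which send unstable leaves into unstable leaves. The
family is uniformly equicontinuous for the intrinsic distances, and there is
$L>0$ such that all its members satisfy
\begin{equation}\label{eq:coarse}
  \du(hy,hz)\le L\bigl(\du(y,z)+1\bigr).
\end{equation}
\item There are $\eta_0,L_0>0$ such that, if $h\in\cH$ moves all points of
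some unstable leaf by less than $\eta_0$, then~\eqref{eq:coarse} holds on that
leaf with $L=L_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), fix $t$ so large that $X^ty_n$ and $X^tz_n$ lie in a common small
stable plaque for every $n$. On such plaques $\ds$ and $d$ are uniformly
comparable. Hence $\ds(X^ty_n,X^tz_n)\to0$, and~\eqref{eq:lip} gives the claim.

A leaf meets a foliation box in countably many plaques, so a path which lies
in both stays in one plaque. Therefore, given $\eps>0$, there is $\eta>0$ such
that any path of diameter less than $\eta$ contained in an unstable leaf has
endpoints at intrinsic distance less than $\eps$. Apply this to the image
under $h$ of a short leafwise path. In (ii) the image has small diameter by
equicontinuity. In (iii) a path of length at most $\eta_0$ has an image of
diameter at most $3\eta_0$. Cutting a long path into short ones
gives~\eqref{eq:coarse} in both cases.
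\end{proof}

Our main tool from outside dynamics is the following criterion; see
also~\cite{BZ}. It has been used before in the rigidity theory of higher rank
actions~\cite{VW,DSVX}.

\begin{theorem}[Gleason--Palais~{\cite[Corollary~7.4]{GP}}]
\label{thm:GP}
Let $G$ be a locally path-connected Hausdorff topological group. If some
neighborhood of the identity admits a continuous injective map into a
finite-dimensional metric space, then $G$ is a Lie group.
\end{theorem}

\section{The group of slides}
\label{sec:slides}

This section concerns the flow $X^t$ alone. We study the symmetries of $\Wu$
which move points along the center-stable leaves. On the closure of an
unstable leaf, those that can be deformed to the identity form a Lie group.
Its local compactness severely restricts their displacement in the center
direction.

\subsection{Slides and their phases}

Let $F\subset M$ be a non-empty compact saturated set.

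\begin{definition}
A \emph{slide} of $F$ is a homeomorphism $g\colon F\to F$ mapping unstable
leaves onto unstable leaves, together with a continuous function
$\beta_g\colon F\to A$, called its \emph{phase}, such that
\[
  \sigma(g):=\sup_{y\in F}\ds\bigl(\beta_g(y)y,\,g(y)\bigr)<\infty .
\]
We put $\|\beta_g\|=\sup_F|\beta_g|$ and $|g|=\|\beta_g\|+\sigma(g)$.
\end{definition}

Compositions and inverses are given the phases
\begin{equation}\label{eq:phase}
  \beta_{gh}(y)=\beta_g(hy)\beta_h(y),\qquad
  \beta_{g^{-1}}(gy)=\beta_g(y)^{-1}.
\end{equation}
By~\eqref{eq:lip} and the triangle inequality,
\begin{equation}\label{eq:sigma}
  \sigma(gh)\le\sigma(g)+Ce^{\kappa\|\beta_g\|}\sigma(h),\qquad
  \sigma(g^{-1})\le Ce^{\kappa\|\beta_g\|}\sigma(g).
\end{equation}
Thus the slides form a group $G(F)$. If $\beta_g\equiv e$, we simply have
$\sigma(gh)\le\sigma(g)+\sigma(h)$. An element $a\in A$ with $aF=F$ is a slide
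with constant phase $a$. When $\tau(a)\ge0$, we get from~\eqref{eq:phase}
and~\eqref{eq:s} that
\begin{equation}\label{eq:conj}
  \beta_{aga^{-1}}(y)=a\,\beta_g(a^{-1}y)\,a^{-1},\qquad
  \sigma(aga^{-1})\le Ce^{-\chi\tau(a)}\sigma(g),
\end{equation}
and in particular $|aga^{-1}|\le C|g|$.

\begin{lemma}
\label{lem:topology}
The sets $\{g:|g|<\eps\}$ form a base at the identity for a Hausdorff group
topology on $G(F)$. Convergence in $G(F)$ implies uniform convergence of the
maps and of their phases. The function $|\cdot|$ is bounded on compact sets.
\end{lemma}

\begin{proof}
Only the identity has $|g|=0$. By~\eqref{eq:phase} and~\eqref{eq:sigma},
$|g_n|\to0$ and $|h_n|\to0$ imply $|g_nh_n^{-1}|\to0$. To get a group topology
it remains to check that $f_n=gh_ng^{-1}$ satisfies $|f_n|\to0$ for fixed $g$.
The maps $h_n$, and hence the maps $f_n$, tend to the identity uniformly. Also
\[
  \beta_{f_n}(gy)=\beta_g(h_ny)\,\beta_{h_n}(y)\,\beta_g(y)^{-1}
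  \longrightarrow e
\]
uniformly in $y$. So $d(\beta_{f_n}(y)y,f_ny)\to0$ uniformly. Since
$\sigma(f_n)$ is bounded by~\eqref{eq:sigma}, Lemma~\ref{lem:leafwise}(i)
gives $\sigma(f_n)\to0$.

If $|h|\to0$, then $hg\to g$ uniformly, and the distance from $\beta_{hg}(y)$
to $\beta_g(y)$ is at most $|h|$. Finally, $|hg|\le|h|+Ce^{\kappa|h|}|g|$, so
$|\cdot|$ is locally bounded.
\end{proof}

Let $G_0(F)$ be the path component of the identity. Following~\cite{GP}, we
give it a finer topology. Let $U_\eps$ be the set of slides which can be
joined to the identity by a path in $\{g:|g|<\eps\}$. Paths can be multiplied,
inverted and conjugated pointwise, so the sets $U_\eps$ form a base at the
identity for a Hausdorff group topology. From now on $G_0(F)$ carries this
topology. A path $g_s$ in $G(F)$ starting at the identity is still continuous
in $G_0(F)$, because $g_sg_{s_0}^{-1}\in U_\eps$ for $s$ close to $s_0$.
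Consequently $G_0(F)$ is path-connected and locally path-connected.

\subsection{Slides of the closure of a leaf}

In this subsection $F=\overline{\Wu(p)}$ for some $p\in M$.

\begin{lemma}
\label{lem:free}
A slide $g\in G(F)$ with $|g|\le\eps_0$ and $g(p)=p$ is the identity of $G(F)$.
\end{lemma}

\begin{proof}
If $\du(gy,y)\le\eps_0$, then both $(\beta_g(y),gy)$ and $(e,y)$ are product
coordinates of $(y,y)$, so $gy=y$ and $\beta_g(y)=e$. The function
$y\mapsto\du(gy,y)$ is finite on the leaf $\Wu(p)$, and it is continuous in
the intrinsic topology by Lemma~\ref{lem:leafwise}(ii). It vanishes at $p$ and
takes no value in $(0,\eps_0]$, so it vanishes on the whole leaf. This leaf is
dense in $F$.
\end{proof}

\begin{proposition}
\label{prop:lie}
$G_0(F)$ is a connected Lie group.
\end{proposition}

\begin{proof}
The map $g\mapsto g(p)\in M$ is continuous. By Lemma~\ref{lem:free}, applied
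to $h^{-1}g$, it is injective on $U_\eps$ for small $\eps$. Now use
Theorem~\ref{thm:GP}.
\end{proof}

The next proposition is the key step of the paper.

\begin{proposition}
\label{prop:constant}
Suppose that $X^TF=F$ for some $T>0$. Then every $g\in G_0(F)$ has constant
phase.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:lie} we can choose $\eps$ so that $U_{C\eps}$ has
compact closure in $G_0(F)$. Let $g\in U_\eps$. Applying~\eqref{eq:conj} along
a path from the identity to $g$, we get
\[
  X^{nT}gX^{-nT}\in U_{C\eps},\qquad n\ge0 .
\]
Since $X^{nT}$ is central in $A$, the phase of this slide is
$\beta_g\circ X^{-nT}$. By Lemma~\ref{lem:topology} these functions have a
uniformly convergent subsequence $\beta_g\circ X^{-n_jT}$. We may assume that
$m_j=n_{j+1}-n_j\to\infty$. Composition with $X^{n_jT}$ preserves the uniform
distance between functions on $F$. Hence
\[
  \beta_g\circ X^{-m_jT}\longrightarrow\beta_g\qquad\text{uniformly on }F.
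\]
If $y\in\Wu(p)$, then $d(X^{-m_jT}y,X^{-m_jT}p)\to0$, and uniform continuity
of $\beta_g$ gives $\beta_g(y)=\beta_g(p)$. So $\beta_g$ is constant on $F$.
The slides with constant phase form a subgroup, and $U_\eps$ generates the
connected group $G_0(F)$.
\end{proof}

Local compactness also lets us take limits without losing invertibility.

\begin{lemma}
\label{lem:complete}
Let $(g_T)_{T\ge0}$ be a path in $G(F)$ starting at the identity, and suppose
that $\sup_{s\ge0}|g_{T+s}g_T^{-1}|\to0$ as $T\to\infty$. Then $g_T$ converges
in $G_0(F)$ to a slide $g$. In particular $g_T\to g$ and $g_T^{-1}\to g^{-1}$
uniformly on $F$.
\end{lemma}

\begin{proof}
Given $\eps$, for all large $T$ the path $s\mapsto g_{T+s}g_T^{-1}$ starts at
the identity and stays in $\{|\cdot|<\eps\}$. So $g_{T+s}\in U_\eps g_T$ for
all $s\ge0$. As $U_\eps$ is relatively compact for small $\eps$, the path has
an accumulation point $g\in G_0(F)$ as $T\to\infty$. For every $\eps$ we then
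have $gg_T^{-1}\in\overline{U_\eps}$ for all large $T$, which means that
$g_T\to g$.
\end{proof}

\subsection{Blocks of an Anosov flow}

In this subsection $K$ is trivial, so $A=\R$. In the absence of a dense leaf
we need to cover $M$ by leaf closures to which slides of $M$ can be
restricted. Call $F=\overline{\Wu(p)}$ a \emph{block based at $p$} if
$\Ws(p)\subset F$ and $X^TF=F$ for some $T>0$. The flow takes blocks to
blocks. The next proof adapts the argument behind the Anosov
alternative~\cite{Plante,Bowen}.

\begin{lemma}
\label{lem:blocks}
There are finitely many blocks $F_1,\dots,F_m$ such that
$M=\bigcup_{i}\bigcup_{t\in\R}X^tF_i$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $T>0$, and let $V=X^TV$ be a union of open
subsets of weak unstable leaves. The sets $V_R=\{y:\ds(y,V)<R\}$ are open by
transversality. Their union $O(V)$ consists of the stable leaves which
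meet~$V$. We claim that
\begin{equation}\label{eq:density}
  \text{every compact set }S=X^TS\text{ contained in }O(V)
  \text{ is contained in }\overline V .
\end{equation}
Indeed, $S\subset V_R$ for some $R$, and so $S=X^{nT}S$ lies within distance
$CRe^{-\chi nT}$ of $V$ for every $n\ge0$.

Let $\Lambda$ be a minimal set of the weak stable foliation, and put
$\cB(\Lambda)=\bigcup_{y\in\Lambda}\Wu(y)$. This set is flow-invariant, its
points are backward asymptotic to $\Lambda$, and by the product structure it
contains the $\delta_0$-neighborhood of $\Lambda$. Hence it is open. Distinct
minimal sets are disjoint, so their sets $\cB(\Lambda)$ are disjoint as well.
Each of these contains a $\delta_0$-ball, so there are only finitely many.
Let $\cB$ be their union. The closure of any weak stable leaf contains a
minimal set, so the leaf meets $\cB$. By flow invariance every strong stable
leaf meets $\cB$. Now~\eqref{eq:density}, with $V=\cB$ and $S=M$, shows that
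$\cB$ is dense.

Fix one $\Lambda$. It contains a recurrent point, so the closing lemma gives a
periodic point $p\in\cB(\Lambda)$, of period $T$ say. Being backward
asymptotic to $\Lambda$, the point $p$ belongs to $\Lambda$. Let $S$ be
minimal among the non-empty compact subsets of $\Lambda$ which are unions of
stable leaves and satisfy $X^TS=S$. Then $X^{[0,T]}S$ is a compact union of
weak stable leaves, so it equals $\Lambda$. Moving $S$ by the flow, we may
assume that $p\in S$.

Let $F=\overline{\Wu(p)}$ and $V=X^{(-\eps,\eps)}\Wu(p)$. The set
$S\setminus O(V)$ is a compact $X^T$-invariant union of stable leaves, and it
misses $p$. So it is empty, and~\eqref{eq:density} gives
$S\subset X^{[-\eps,\eps]}F$. Letting $\eps\to0$ we obtain
$\Ws(p)\subset S\subset F$. Thus $F$ is a block. The compact saturated set
$X^{[0,T]}F$ contains $\Lambda$, hence also $\cB(\Lambda)$. The union of these
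finitely many compact sets contains the dense set $\cB$, and therefore
equals~$M$.
\end{proof}

\begin{lemma}
\label{lem:block-invariant}
Let $F$ be a block based at $p$. If $g\in G(M)$ and $\beta_g(p)=0$, then
$gF=F$.
\end{lemma}

\begin{proof}
For any $h\in G(M)$ and $b=\beta_h(p)$ we have
$h(p)\in\Ws(X^bp)\subset X^bF$, so $hF=\overline{\Wu(hp)}\subset X^bF$. Taking
$h=g$ and $h=g^{-1}$, we get
\[
  F\subset g^{-1}F\subset X^bF
\]
for some $b\in\R$. Iterating the inclusion $F\subset X^bF$ gives
$X^bF\subset X^{nb}F$ for all $n\ge1$. Let $X^TF=F$, and choose $n_j\ge1$ with
$n_jb\to0$ modulo $T$. In the limit we obtain $X^bF\subset F$. Hence
$g^{-1}F=F$.
\end{proof}

\begin{proposition}
\label{prop:leafwise-phase}
For any Anosov flow and any $g\in G_0(M)$, the phase $\beta_g$ is constant on
each unstable leaf.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:blocks} a given leaf lies in a block $F$, based at $p$ say.
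Let $g_s$ be a path from the identity to $g$ and put $b(s)=\beta_{g_s}(p)$. By
Lemma~\ref{lem:block-invariant} the slides $X^{-b(s)}g_s$ preserve $F$.
Restriction to $F$ does not increase $|\cdot|$, so they define a path in
$G(F)$ starting at the identity. Proposition~\ref{prop:constant}, applied to
its endpoint, shows that $\beta_g-\beta_g(p)$ is constant on $F$.
\end{proof}

\section{Proofs}
\label{sec:proofs}

Throughout this section we assume that either $K$ is trivial or $\Wu$ has a
dense leaf. The flow $Y^t$ has a uniformly expanding foliation, and
$\varphi\colon N\to M$ is an unstable equivalence.

The first and the last steps of the argument come from earlier work. We start,
as in~\cite{Burniol,Gogolev}, by writing the displacement of $Y^t$ in the
product coordinates of $X^t$. We end with the correcting maps
of~\cite{Abe,Burniol}, in the two-sided form used in~\cite{Gogolev}. In
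between, we do not try to prove that the stable component of the displacement
vanishes. Instead we regard the stable and center components together as a
one-parameter group of slides. Section~\ref{sec:slides} lets us make its phase
constant, and we then remove the stable component by changing the equivalence.

\subsection{The projected flow}

Let $\hY^t=\varphi\circ Y^t\circ\varphi^{-1}$. This is a continuous flow, and
$\hY^t\in\cH$ for all $t$.

\begin{lemma}
\label{lem:projection}
There is a continuous one-parameter subgroup $Z^t$ of $G(M)$ such that
\begin{equation}\label{eq:ZY}
  \sup\bigl\{\du(Z^ty,\hY^ty):y\in M,\ |t|\le t_0\bigr\}<\infty
  \qquad\text{for every }t_0>0.
\end{equation}
\end{lemma}

\begin{proof}
For small $|t|$ let $(\beta_t(y),Z^ty)$ be the product coordinates of
$(y,\hY^ty)$. They are continuous in $y$, and the quantities $|\beta_t(y)|$,
$\ds(\beta_t(y)y,Z^ty)$ and $\du(Z^ty,\hY^ty)$ tend to zero uniformly as
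$t\to0$. We have
\begin{equation}\label{eq:triangle}
 \du(Z^sZ^ty,\hY^{s+t}y)\le
 \du(Z^sZ^ty,\hY^sZ^ty)+\du(\hY^sZ^ty,\hY^s\hY^ty).
\end{equation}
By Lemma~\ref{lem:leafwise}(ii) the right-hand side is uniformly small when
$s$ and $t$ are small. The element $a=\beta_s(Z^ty)\beta_t(y)$ is also small,
and so is $\ds(ay,Z^sZ^ty)$, by~\eqref{eq:lip}. Uniqueness of product
coordinates now gives
\[
  Z^{s+t}=Z^sZ^t,\qquad \beta_{s+t}(y)=\beta_s(Z^ty)\beta_t(y)
\]
for small $s$ and $t$. In particular $Z^t$ is a homeomorphism with inverse
$Z^{-t}$. Both maps send unstable leaves into unstable leaves, because
$Z^{\pm t}y\in\Wu(\hY^{\pm t}y)$. So $Z^t$ is a slide with phase $\beta_t$,
and $|Z^t|\to0$ as $t\to0$. This local one-parameter subgroup extends to $\R$
by $Z^t=(Z^{t/n})^n$. Finitely many applications of~\eqref{eq:triangle}
and~\eqref{eq:coarse} give~\eqref{eq:ZY}.
\end{proof}

We call $Z^t$ the \emph{projected flow} of $\varphi$ and denote its phase by
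$\beta_t$. Note that $Z^t\in G_0(M)$ and that $\beta_t(y)$ is continuous in
$(t,y)$.

\begin{lemma}
\label{lem:theta}
As $T\to+\infty$, the maps $\Theta_T=Y^{-T}\circ\varphi^{-1}\circ Z^T$
converge uniformly to a continuous map $\Theta\colon M\to N$. It satisfies
\[
  \Theta\circ Z^t=Y^t\circ\Theta,\qquad
  D:=\sup_{y\in M}\du_Y(\Theta y,\varphi^{-1}y)<\infty .
\]
\end{lemma}

\begin{proof}
Let $T\ge0$, $0\le s\le1$ and $z=Z^Ty$. The points $\Theta_{T+s}y$ and
$\Theta_Ty$ are the images of $Z^sz$ and $\hY^sz$ under
$Y^{-T-s}\circ\varphi^{-1}$. By~\eqref{eq:ZY}, by~\eqref{eq:coarse} for
$\varphi^{-1}$, and by contraction, their $\du_Y$-distance is at most a
constant times $e^{-\chi T}$. This proves the convergence and the bound.
Finally, let $T\to\infty$ in $\Theta_T\circ Z^t=Y^t\circ\Theta_{T+t}$.
\end{proof}

\subsection{The direction of time}

We must exclude, among other things, that $Z^t$ moves points only along stable
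leaves. We show that such a flow would stretch unstable leaves at most
polynomially.

\begin{lemma}
\label{lem:positive}
Let $a_t$ be a one-parameter subgroup of $A$, with $\tau(a_t)=\lambda t$.
Suppose that $\beta_t(y)=a_t$ for all $t\in\R$ and all $y$ in a non-empty
saturated $Z^t$-invariant set $S$. Then $\lambda>0$.
\end{lemma}

\begin{proof}
Every leaf of $\Wu_Y$ is unbounded, since for each $t$ it contains the
$Y^t$-image of a plaque of definite size. So we can choose $y,y'$ on one
unstable leaf in $S$ with $\du_Y(\varphi^{-1}y,\varphi^{-1}y')>2D$. Then
$\Theta y$ and $\Theta y'$ are distinct points of one leaf, and
Lemma~\ref{lem:theta} gives
\[
 \du_Y(\varphi^{-1}Z^ny,\varphi^{-1}Z^ny')
 \ge C^{-1}e^{\chi n}\du_Y(\Theta y,\Theta y')-2D .
\]
By~\eqref{eq:coarse} for $\varphi^{-1}$, the distance $\du(Z^ny,Z^ny')$ grows
at least exponentially in $n$.

Assume that $\lambda\le0$. Let $w\in S$, $j\ge0$ and $z=Z^jw$. Since
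$\tau(a_{-j-1})\ge0$ and $\beta_1(z)=a_1$, inequality~\eqref{eq:s} gives
\[
 \ds(a_{-j}Z^jw,\,a_{-j-1}Z^{j+1}w)
 =\ds(a_{-j-1}a_1z,\,a_{-j-1}Z^1z)\le C\sigma(Z^1).
\]
Summing over $j$, we get $\ds(w,a_{-n}Z^nw)\le Cn\,\sigma(Z^1)$. Hence, for
$T\ge0$, the map
\[
  h=X^Ta_{-n}Z^nX^{-T}\in\cH
\]
moves the points of $X^TS$ by at most $C^2n\,\sigma(Z^1)e^{-\chi T}$. This is
less than $\eta_0$ if we take $T=\chi^{-1}\log n+T_0$ with a suitable constant
$T_0$. Now $Z^n=(a_nX^{-T})\,h\,X^T$ and $\tau(a_nX^{-T})\le0$.
By~\eqref{eq:u}, Lemma~\ref{lem:leafwise}(iii) and~\eqref{eq:lip},
\[
  \du(Z^ny,Z^ny')\le CL_0\bigl(Ce^{\kappa T}\du(y,y')+1\bigr)
  =O(n^{\kappa/\chi}).
\]
This contradicts the exponential growth.
\end{proof}

\subsection{The stable and unstable corrections}

\begin{proposition}
\label{prop:conjugacy}
Suppose that for each $t$ the phase $\beta_t$ is a constant $a_t\in A$. Then
$a_t$ is a one-parameter subgroup with $\tau(a_t)=\lambda t$, $\lambda>0$, and
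$\varphi$ is isotopic through unstable equivalences to a homeomorphism $\psi$
such that $\psi\circ Y^t=a_t\circ\psi$ for all $t$.
\end{proposition}

\begin{proof}
The map $t\mapsto a_t$ is a continuous homomorphism by~\eqref{eq:phase}, and
$\lambda>0$ by Lemma~\ref{lem:positive}.

We first correct along the stable leaves. The slides $\Psi_T=a_TZ^{-T}$ have
trivial phase, depend continuously on $T$, and satisfy
$\Psi_{T+s}\Psi_T^{-1}=a_T\Psi_sa_T^{-1}$. So~\eqref{eq:conj} gives
\begin{equation}\label{eq:cauchy}
  |\Psi_{T+s}\Psi_T^{-1}|\le Ce^{-\chi\lambda T}\sigma(\Psi_s),
  \qquad s,T\ge0 .
\end{equation}
In particular
$\sigma(\Psi_{T+s})\le\sigma(\Psi_T)+Ce^{-\chi\lambda T}\sigma(\Psi_s)$. Since
$\sigma(\Psi_s)$ is bounded for $0\le s\le1$, summing a geometric series shows
that it is bounded for all $s\ge0$. Thus the left-hand side
of~\eqref{eq:cauchy} tends to zero as $T\to\infty$, uniformly in $s$. It
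follows that $\Psi_T$ converges uniformly to a continuous map
$\Psi\colon M\to M$. From $\Psi_TZ^t=a_t\Psi_{T-t}$ we get
\begin{equation}\label{eq:Psi}
  \Psi\circ Z^t=a_t\circ\Psi .
\end{equation}

We claim that $\Psi\in\cH$. The manifold $M$ is covered by leaf closures $F$
which are invariant under all $\Psi_T$. Indeed, if there is a dense leaf we
take $F=M$, and if $K$ is trivial we take the blocks, using
Lemmas~\ref{lem:blocks} and~\ref{lem:block-invariant}. By~\eqref{eq:cauchy}
and Lemma~\ref{lem:complete}, each restriction $\Psi|_F$ is a slide of $F$,
and $\Psi_T^{-1}|_F$ converges to its inverse. Hence the pointwise limit of
$\Psi_T^{-1}$ exists on all of $M$ and is a two-sided inverse of $\Psi$. So
$\Psi$ is a continuous bijection, and therefore a homeomorphism. Every
unstable leaf lies in some $F$, so it is mapped onto an unstable leaf. This
proves the claim.

Now we correct along the unstable leaves. Let $\varphi_1=\Psi\circ\varphi$.
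By~\eqref{eq:Psi}, for $y=\varphi(x)$ we have
\[
  \du(\varphi_1Y^sx,\,a_s\varphi_1x)=\du(\Psi\hY^sy,\,\Psi Z^sy).
\]
By~\eqref{eq:ZY} and~\eqref{eq:coarse} this is bounded uniformly in $x\in N$
and $0\le s\le1$. Put $\psi_T=a_{-T}\circ\varphi_1\circ Y^T$. We use the bound
at the point $Y^Tx$ and apply $a_{-T-s}$. By~\eqref{eq:u}, the distance
$\du(\psi_{T+s}x,\psi_Tx)$ is at most a constant times $e^{-\chi\lambda T}$.
So $\psi_T$ converges uniformly to a continuous map $\psi$ with
\begin{equation}\label{eq:psi}
  \psi\circ Y^t=a_t\circ\psi,\qquad \psi(x)\in\Wu(\Psi\varphi(x)).
\end{equation}
By~\eqref{eq:Psi} we have $\psi_T^{-1}=\Theta_T\circ\Psi^{-1}$, and these maps
converge uniformly by Lemma~\ref{lem:theta}. Therefore $\psi$ is a
homeomorphism, and by~\eqref{eq:psi} it is an unstable equivalence. The
isotopy is the family $\Psi_T\circ\varphi$ followed by the family $\psi_T$,
with $T\in[0,\infty]$ in both.
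\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Addendum~\ref{add:expanding}}

Let $K$ be trivial. By Proposition~\ref{prop:conjugacy} it suffices to make
the phases $\beta_t$ constant, possibly after an isotopy of $\varphi$.

Identify two points of $M$ if they cannot be separated by a continuous real
function which is constant on unstable leaves. Let $\theta\colon M\to Q$ be
the quotient map. The space $Q$ is compact, connected and Hausdorff, and both
$X^t$ and $\hY^t$ induce continuous flows on it. Each block $F_i$ of
Lemma~\ref{lem:blocks} projects to a single point, whose orbit under the flow
induced by $X^t$ is compact. These finitely many orbits cover the connected
space $Q$, so $Q$ is one orbit. Thus $Q$ is a point or a circle.

If $Q$ is a point, then $\beta_t$ is constant by
Proposition~\ref{prop:leafwise-phase}, and we are done.

Otherwise identify $Q$ with $\R/c\Z$ so that $\theta(X^ty)=\theta(y)+t$. The
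map $\theta$ is constant on stable leaves, because $\theta(X^ty)-\theta(X^tz)$
does not depend on $t$. Let $Y_Q^t$ be the flow induced by $\hY^t$. Since
$Z^ty$ lies on the unstable leaf of $\hY^ty$ and on the stable leaf of
$X^{\beta_t(y)}y$,
\begin{equation}\label{eq:circle}
  Y_Q^t(\theta(y))=\theta(Z^ty)=\theta(y)+\beta_t(y).
\end{equation}
Suppose that $Y_Q^t$ has a stationary point $q$. Then $S=\theta^{-1}(q)$ is
saturated and $Z^t$-invariant. On $S$ we have $\beta_t\in c\Z$, and so
$\beta_t=0$ by continuity in $t$. This contradicts Lemma~\ref{lem:positive}.

A continuous flow on the circle without stationary points consists of a single
periodic orbit. So some orientation-preserving homeomorphism conjugates
$Y_Q^t$ to a translation flow $q\mapsto q+\lambda t$, $\lambda\ne0$. Write
this homeomorphism as $q\mapsto q+b(q)$, with $b\colon Q\to\R$ continuous, and
define
\[
  \Xi_r(y)=X^{r\,b(\theta(y))}(y),\qquad 0\le r\le1 .
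\]
The map $\Xi_r$ covers $q\mapsto q+rb(q)$, which is a homeomorphism of $Q$
because its lift is a convex combination of increasing homeomorphisms. On each
fiber of $\theta$ the map $\Xi_r$ agrees with a time map of the flow. Hence
$\Xi_r\in\cH$. Replace $\varphi$ by $\Xi_1\circ\varphi$, and $Z^t$ by the
projected flow of this new equivalence. Then $Y_Q^t(q)=q+\lambda t$.
Now~\eqref{eq:circle} gives $\beta_t-\lambda t\in c\Z$, so
$\beta_t\equiv\lambda t$ by continuity. Proposition~\ref{prop:conjugacy}
completes the proof.\qed

\section{Proofs of Theorems~\ref{thm:structure} and~\ref{thm:extension}}
\label{sec:dense}

Suppose that $\Wu$ has a dense leaf. Then Propositions~\ref{prop:lie}
and~\ref{prop:constant} apply to $F=M$. So $G_0(M)$ is a connected Lie group,
and the phase is a continuous homomorphism $G_0(M)\to A$. In particular,
Proposition~\ref{prop:conjugacy} applies to every unstable equivalence,
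without a preliminary isotopy.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
All unstable leaves are dense by Theorem~\ref{thm:alternative}. Let $\cN$ be
the kernel of the phase homomorphism $G_0(M)\to\R$. It is a closed normal
subgroup, hence a Lie group, and it satisfies (i). It is connected, being the
image of $G_0(M)$ under $g\mapsto X^{-\beta_g}g$.

Join $g\in\cN$ to the identity by a path in $\cN$. The function $\sigma$ is
bounded on this path, so~\eqref{eq:conj} shows that $X^tgX^{-t}\to\id$ in
$\cN$ as $t\to+\infty$. A connected Lie group with an automorphism whose
iterates take every element to the identity in the limit is nilpotent and
simply connected~\cite{Siebert}. If $g$ has a fixed point, then so does
$X^tgX^{-t}$. For large $t$ the latter slide is trivial by
Lemma~\ref{lem:free}, since every leaf is dense. So the action is free.

Given $\varphi$, let $\Psi$ and $\psi$ be the maps from the proof of
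Proposition~\ref{prop:conjugacy}. By Lemma~\ref{lem:complete}, $\Psi$ is the
limit in $G_0(M)$ of the slides $\Psi_T\in\cN$, so $\Psi\in\cN$.
By~\eqref{eq:psi}, the homeomorphism $u=\Psi\circ\varphi\circ\psi^{-1}$
preserves each unstable leaf. Thus $\varphi=\Psi^{-1}\circ u\circ\psi$, which
is (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Apply Proposition~\ref{prop:conjugacy} and write $a_t=(\lambda t,k(t)^{-1})$.
\end{proof}

\section{An algebraic example}
\label{sec:example}

\begin{proof}[Proof of Remark~\ref{rem:example}]
We recall Tomter's construction~\cite{Tomter}. Let $\mathcal O$ be an order in
a quaternion division algebra over $\mathbb Q$ which splits over $\R$. It is a
lattice in the space $V$ of real $2\times2$ matrices, and its elements of norm
one form a cocompact lattice $\Gamma\subset\mathrm{SL}_2(\R)$. Let
$\mathrm{SL}_2(\R)$ act on $V$ by left multiplication, and put
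\[
  M=\bigl(\mathrm{SL}_2(\R)\ltimes V\bigr)\big/
    \bigl(\Gamma\ltimes\mathcal O\bigr).
\]
Let $X^t$ be left translation by $\exp(tH)$, where
$H=\operatorname{diag}(1,-1)$. We trivialize $TM$ by right-invariant vector
fields, so that left translation by $g$ has derivative $\operatorname{Ad}(g)$.

Let $\mathfrak n^+$ and $\mathfrak n^-$ be the strictly upper and strictly
lower triangular subalgebras of $\mathfrak{sl}_2$. Let $V^+$ and $V^-$ consist
of the matrices in $V$ with zero second row and zero first row, respectively.
The operator $\operatorname{ad}H$ has kernel $\R H$, and it acts by $\pm2$ on
$\mathfrak n^\pm$ and by $\pm1$ on $V^\pm$. So $X^t$ is Anosov, with
\[
  E^u=\mathfrak n^+\oplus V^+,\qquad E^s=\mathfrak n^-\oplus V^- .
\]
Since $[\mathfrak n^+,\mathfrak n^-]=\R H$, the bundle $E^s\oplus E^u$ is not
integrable. The flow preserves volume, so it is transitive, and it is mixing
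by Theorem~\ref{thm:alternative}. On the other hand, $E=V^-$ and
$E\oplus E^u=\mathfrak n^+\oplus V$ are subalgebras, so they are integrable.

For $v\in V^-$ the operator $\operatorname{Ad}(v)$ is the identity on $V$ and
sends $\xi\in\mathfrak{sl}_2$ to $\xi-\xi v$, where $\xi v\in V$. As
$\mathfrak n^+V^-\subset V^+$, it preserves $E^u$. So translation by $v$ is an
unstable self-equivalence. But $\operatorname{Ad}(v)H=H+v$, which does not lie
in $\R H\oplus E^u$ when $v\ne0$. Hence this translation does not preserve the
weak unstable foliation.
\end{proof}

In this example the group $\cN$ constructed in Section~\ref{sec:dense}
contains $V^-\cong\R^2$, and the factor $g$ in Theorem~\ref{thm:structure}
cannot be omitted.

\end{document}
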